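\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hspace*{\fill}$\square$\medskip}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{Noncomputable Barriers between Metrics\\
with a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every closed manifold of dimension $n\ge5$, for every
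computable function $f$ and all large $D$, there are metrics with
$\Ric\ge-(n-1)$ and diameter at most $D$ which cannot be joined, even up to
diffeomorphism, through metrics with $\Ric\ge-(n-1)$ and diameter at most
$f(D)$.
\end{abstract}

\section{Introduction}

A basic question about any class of Riemannian metrics is whether two of its
members can be deformed into each other within the class. For classes defined
by bounds on curvature and diameter, Nabutovsky and Weinberger found an
obstruction which comes from logic \cite{NW1,NW2}, building on \cite{Na1}.
See also \cite{We}. On any closed manifold of dimension at least five, there
are metrics with $|\sec|\le1$ and diameter at most $D$ which can be joined
through metrics with $|\sec|\le1$ only if the diameter is allowed to become
enormous on the way. No computable function of $D$ bounds the diameter that
is needed.

One half of their argument uses only Ricci curvature. They construct homology
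spheres of positive simplicial volume which no algorithm can tell apart from
$S^n$. By an inequality of Gromov \cite{Gr2}, these cannot collapse when
$\Ric\ge-(n-1)$. It is therefore natural to ask whether the barriers survive
when the deformation is required to keep only this lower Ricci bound. To our
knowledge this has remained open. Here we show that they do.

For a closed connected $n$-manifold $M$, let $\cR(M,D)$ be the space of
smooth metrics on $M$ with
\[
\Ric\ge-(n-1),\qquad \diam\le D,
\]
and let $\cM(M,D)$ be its quotient by all diffeomorphisms. We use the $C^0$
topology. The result then also holds in any finer topology.

\begin{theo}\label{main}
Let $n\ge5$, let $M$ be a closed connected $n$-manifold, and let
$f:\mathbb N\to\mathbb N$ be computable with $f(D)\ge D$. For all
sufficiently large integers $D$:
\begin{enumerate}
\item At least $D/\log D$ connected components of $\cM(M,f(D))$ contain a
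metric with $|\sec|\le1$ and $\diam\le D$.
\item In one such component every metric has $\vol\ge e^{cD}$ and
$\diam\ge cD$, where $c>0$ depends only on $n$.
\end{enumerate}
\end{theo}

Thus even on the sphere there are metrics whose diameter cannot be reduced by
more than a fixed factor without first being increased by a noncomputable
amount. The barriers are always finite.

\begin{ex}{\em
Join two metrics in $\cR(M,D)$ by a straight segment. The curvature along the
segment is bounded, so a large multiple of it satisfies $\Ric\ge-(n-1)$.
Scaling up, following this segment, and scaling down joins the two metrics in
$\cR(M,D')$ for some $D'$.}
\end{ex}

The other half of the argument in \cite{NW1} does need sectional curvature.
A volume bound is converted into control of the local topology, so that
Gromov--Hausdorff close manifolds have the same fundamental group. An
algorithm can then follow a path of metrics through a finite net. With a
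Ricci bound this step is false. Noncollapsed manifolds can have unbounded
Betti numbers \cite{Pe}, and their fundamental groups are not determined by
their Gromov--Hausdorff limit \cite{Ot,Br}.

We therefore make no use of Gromov--Hausdorff distance. We define a
simplicial volume at scale $L$, written $\|M,g\|_L$, which sees only paths
and homotopies of length at most $L$. It can be large on a simply connected
manifold, if short loops are hard to contract. Our main estimate says that it
keeps the volume large along a whole deformation.

Call a finite sequence of metrics in $\cR(M,D)$ a {\em $D$-chain} if
consecutive terms are related by a diffeomorphism which, together with its
inverse, is $2$-Lipschitz. The classes of the resulting equivalence relation
are open and diffeomorphism invariant. So two metrics in one component of
$\cM(M,D)$ are joined by a $D$-chain.

\begin{theo}\label{chain}
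For each $n\ge2$ there is an integer $C$ with the following property. Put
$\Theta(D)=\exp\exp\exp\exp(CD)$. Let $M$ be a closed connected oriented
$n$-manifold, let $D\ge1$, and let $g\in\cR(M,D)$ have volume at least $1$.
If $g$ is joined to $g'$ by a $D$-chain, then for any base point
\[
\|M,g\|_{\Theta(D)}\le(8n)^n\max\{1,\vol(M,g')\}.
\]
\end{theo}

In Section~\ref{short} we define $\|M,g\|_L$ and a finite object, the
relative nerve. We show that the nerve determines the function
$L\mapsto\|M,g\|_L$ up to a fixed rescaling of $L$
(Theorem~\ref{transfer}). No curvature bound is used there. In
Section~\ref{ricci} we bound the number of possible nerves, prove Gromov's
inequality at a finite scale, and deduce Theorem~\ref{chain}. In
Section~\ref{appl} we combine this with the homology spheres of \cite{NW1} to
prove Theorem~\ref{main}. The appendix contains the one algorithm that we
need.

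Several of the tools are adapted from earlier work. Homotopies of bounded
length appear in the theory of almost flat manifolds \cite{BK} and in
Nabutovsky's effective universal covers \cite{Na2}. Counting geodesics by
integrating the Jacobian of the exponential map goes back to Berger and Bott
\cite{BB}, and counting short loops by volume comparison gives Anderson's
finiteness theorem \cite{An}. Passing to the image of a local object at a
larger scale is a device used by Gromov for homology \cite{Gr1} and by
Sormani and Wei for covers of balls \cite{SW}. The weights in
Proposition~\ref{gromov} are those of Gromov's smoothing method \cite{Gr2}.

In their smaller space of metrics, Nabutovsky and Weinberger obtain many more
components, and also local minima of the diameter on the Gromov--Hausdorff
closure. We claim neither of these refinements here.

\section{Short Paths and Simplicial Volume}\label{short}

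In this section and the next, $M$ is a closed connected oriented Riemannian
manifold of dimension $n\ge2$ with a base point $p$. We omit the metric from
the notation when it is clear.

\subsection{Cocycles on Short Paths}

A path is a Lipschitz map $c:[0,1]\to M$. Its length is $|c|$, its reverse is
$c^{-1}$, and $cc'$ is $c$ followed by $c'$. We write $c\simeq_Lc'$ if the
constant speed reparametrizations of $c$ and $c'$ are homotopic, with fixed
endpoints, through $L$-Lipschitz paths.

Let $T_k(L)$ be the space of tuples $(c_0,\dots,c_k)$ of $L$-Lipschitz paths
which start at $p$ and have a common, but arbitrary, endpoint. It is compact
in the uniform topology. We use three elementary facts.

\begin{enumerate}
\item[(P1)] An $L$-Lipschitz path is joined to its constant speed
reparametrization through $L$-Lipschitz paths, by interpolating the
parameter. If $c\simeq_Lc'$, then
$\alpha c\beta\simeq_{L+|\alpha|+|\beta|}\alpha c'\beta$. Also $cc^{-1}$ is
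$\simeq_{2|c|}$ to a constant path.
\item[(P2)] Given $L$ and $\epsilon>0$, any two sufficiently close
$L$-Lipschitz paths are joined through $(L+\epsilon)$-Lipschitz paths by
pointwise geodesic interpolation.
\item[(P3)] The path component of a tuple in $T_k(L)$ does not change when an
entry $c$ is replaced by $c'\simeq_Lc$. Nor does it change when one and the
same arc is appended to all entries, provided all lengths remain at most $L$.
\end{enumerate}

\begin{defn}{\em
A {\em $k$-cochain at scale $L$} is a locally constant function
$a:T_k(L)\to\mathbb R$. Its coboundary is
\[
\delta a(c_0,\dots,c_{k+1})=\sum_j(-1)^j
a(c_0,\dots,\widehat{c_j},\dots,c_{k+1}).
\]
A {\em cocycle} will always mean an $n$-cochain with $\delta a=0$.}
\end{defn}

Let $N$ be a closed oriented $n$-manifold and $u:N\to M$ a Lipschitz map. An
{\em $L$-system over $u$} is a finite Lipschitz partition of unity
$\{\varphi_i\}$ on $N$, together with continuous maps
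$c_i:\supp\varphi_i\to T_0(L)$ such that $c_i(x)$ ends at $u(x)$. For a
$k$-cochain $a$ we define a bounded $k$-form on $N$ by
\begin{equation}\label{omega}
\omega(a)=\sum_{i_0,\dots,i_k}a\big(c_{i_0}(x),\dots,c_{i_k}(x)\big)\,
\varphi_{i_0}\,d\varphi_{i_1}\wedge\dots\wedge d\varphi_{i_k}.
\end{equation}
Each term is taken to be zero outside the intersection of the supports.

If $L>\diam M$ there is an $L$-system over the identity with smooth
$\varphi_i$. Take a partition of unity subordinate to small balls with
centers $x_i$. Let $c_i(x)$ be a minimal geodesic from $p$ to $x_i$ followed
by the short geodesic from $x_i$ to $x$.

\begin{lem}\label{pairing}
Let $a$ be a cocycle at a scale $L>\diam M$. Then $\int_N\omega(a)$ is the
same for all $L$-systems over $u$. If $\langle a,M\rangle$ denotes its value
for $u=\mathrm{id}_M$, then in general it equals
$\deg(u)\langle a,M\rangle$.
\end{lem}

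\Pf Near a point $x$, only indices with $x\in\supp\varphi_i$ contribute to
(\ref{omega}), and each coefficient may be replaced by its value at $x$.
Since $\sum\varphi_i=1$ and $\sum d\varphi_i=0$, it follows that
$d\omega(a)=\omega(\delta a)$ in the sense of distributions.

Given two systems, combine them on $N\times[0,1]$ using the functions
$(1-t)\varphi_i$ and $t\varphi'_j$. We get a closed form
$\omega_t+dt\wedge\eta_t$ which is polynomial in $t$. Thus
$\partial_t\omega_t=d\eta_t$, and $\int_N\omega_t$ is constant. For the last
statement, use the pullback by $u$ of a smooth system on $M$. \qed

In particular $\langle a,M\rangle$ does not change when $a$ is restricted to
a smaller scale which is still greater than $\diam M$.

\begin{defn}{\em
For $L>\diam M$, the {\em simplicial volume at scale $L$} is
\[
\|M\|_L=\sup\{\langle a,M\rangle:\ a\text{ is a cocycle at scale }L,\
|a|\le1\}.
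\]}
\end{defn}

This is nonincreasing in $L$ and independent of the orientation.

\begin{lem}\label{degree}
Let $u:N\to M$ be a $\lambda$-Lipschitz base point preserving map between
closed connected oriented Riemannian $n$-manifolds. If $L>\diam N$ and
$\lambda L>\diam M$, then
\[
|\deg u|\,\|M\|_{\lambda L}\le\|N\|_L.
\]
\end{lem}

\Pf Composition with $u$ pulls a cocycle $a$ at scale $\lambda L$ back to a
cocycle $u^*a$ at scale $L$. It also turns an $L$-system over $\mathrm{id}_N$
into a $\lambda L$-system over $u$. By Lemma~\ref{pairing},
$\langle u^*a,N\rangle=\deg(u)\langle a,M\rangle$. \qed

Suppose that the $\varphi_i$ of a system over the identity are the
barycentric coordinates of a smooth triangulation. Such systems exist for
every $L>\diam M$, by taking the triangulation fine enough. The coefficients
in (\ref{omega}) are then constant on each $n$-simplex $\Delta$, so
\begin{equation}\label{triang}
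\langle a,M\rangle=\frac1{(n+1)!}\sum_\Delta\ \sum_{i_0,\dots,i_n\in\Delta}
\epsilon_\Delta(i_1,\dots,i_n)\,
a\big(c_{i_0}(x_\Delta),\dots,c_{i_n}(x_\Delta)\big).
\end{equation}
Here $x_\Delta$ is the barycenter, and $\epsilon_\Delta\in\{0,1,-1\}$ is the
sign of $d\varphi_{i_1}\wedge\dots\wedge d\varphi_{i_n}$ on $\Delta$. This
gives the following.

\begin{lem}\label{integer}
If a cocycle $a$ has integer values, then $(n+1)!\,\langle a,M\rangle$ is an
integer.
\end{lem}

Upper bounds for $\|M\|_L$ come from merging homotopic paths.

\begin{lem}\label{group}
Take an $L$-system over the identity. Suppose that at almost every $x$ the
indices with $x\in\supp\varphi_i$ can be divided into groups $G$, such that
$c_i(x)\simeq_Lc_j(x)$ for $i,j$ in the same group, and
\[
\sum_G\Big|\sum_{i\in G}d\varphi_i(x)\Big|\le\Lambda.
\]
Then $\|M\|_L\le\Lambda^n\vol M$.
\end{lem}

\Pf Put $\varphi_G=\sum_{i\in G}\varphi_i$. By (P3), at $x$ the coefficients
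in (\ref{omega}) depend only on the groups. Hence
\[
\omega(a)=\sum a(G_0,\dots,G_n)\,\varphi_{G_0}\,d\varphi_{G_1}\wedge\dots
\wedge d\varphi_{G_n}
\]
at $x$. If $|a|\le1$, this form has norm at most $\Lambda^n$. \qed

\subsection{Relative Nerves}

\begin{defn}\label{nerve}{\em
Let $L_0>\diam M$. For $0\le k\le n+1$, let $\cN_k$ be the set of those path
components of $T_k(2L_0)$ which meet $T_k(L_0)$. Deleting entries defines
face maps between these sets, and hence cocycles on $\cN_n$. By (P2) the map
$T_k(L_0)\to\cN_k$ is locally constant. So a cocycle $a$ on $\cN_n$ gives a
cocycle at scale $L_0$, and $\langle a,M\rangle$ is defined.

The {\em relative nerve} of $M$ at scale $L_0$ consists of the sets
$\cN_0,\dots,\cN_{n+1}$, their face maps, and this linear functional on
cocycles. An isomorphism of relative nerves is a family of bijections which
preserves the face maps and the functional.}
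\end{defn}

Although it is built at one scale, the nerve controls all larger scales.

\begin{theo}\label{transfer}
Let $M$ and $M'$ have diameter at most $D$, and let $L_0\ge4D$. If their
relative nerves at scale $L_0$ are isomorphic, then
\[
\|M'\|_{14L}\le\|M\|_L\qquad\text{for all }L\ge L_0.
\]
\end{theo}

\Pf Let $\theta:\cN\to\cN'$ be the isomorphism. Primes will denote objects
in $M'$.

{\em Loops associated to pairs.} For each element of $\cN_1$, choose a pair
$(\alpha',\beta')\in T'_1(L_0)$ representing its image under $\theta$. For
every pair $(\alpha,\beta)\in T_1(L_0)$ representing that element, set
\[
\ell(\alpha,\beta)=\alpha'(\beta')^{-1}.
\]
This is a loop at $p'$ of length at most $2L_0$.

Let $(c_0,\dots,c_k)\in T_k(L_0)$ with $k\le n+1$, and let
$(c'_0,\dots,c'_k)\in T'_k(L_0)$ represent its image. For $i<j$ the pair
$(c'_i,c'_j)$ is joined in $T'_1(2L_0)$ to the pair chosen for $(c_i,c_j)$,
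because $\theta$ respects faces. Therefore
\begin{equation}\label{edge}
\ell(c_i,c_j)\simeq_{4L_0}c'_i(c'_j)^{-1}.
\end{equation}
For $k=2$ we deform one factor at a time and cancel, to obtain
\begin{equation}\label{triple}
\ell(c_0,c_1)\,\ell(c_1,c_2)\simeq_{6L_0}\ell(c_0,c_2).
\end{equation}

{\em Loops associated to arcs.} For each $x\in M$ fix a minimal geodesic
$\sigma_x$ from $p$ to $x$. If $\eta$ is an arc from $x$ to $y$ with
$|\eta|\le L_0-D$, set $\ell(\eta)=\ell(\sigma_x\eta,\sigma_y)$. Then
\begin{align}
\ell(\eta)&=\ell(\zeta)&&\text{if }\eta\simeq_{L_0-D}\zeta,\label{hom}\\
\ell(\eta)\ell(\zeta)&\simeq_{6L_0}\ell(\eta\zeta)
&&\text{if }|\eta|+|\zeta|\le L_0-D.\label{prod}
\end{align}
The first holds by (P3). For the second, let $\zeta$ run from $y$ to $z$.
Apply (\ref{triple}) to $(\sigma_x\eta\zeta,\sigma_y\zeta,\sigma_z)$, and
note that $(\sigma_x\eta\zeta,\sigma_y\zeta)$ and $(\sigma_x\eta,\sigma_y)$
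give the same element of $\cN_1$.

If $\eta$ is constant, (\ref{prod}) reads
$\ell(\eta)\ell(\eta)\simeq_{6L_0}\ell(\eta)$. Multiplying by
$\ell(\eta)^{-1}$ shows that $\ell(\eta)$ is $\simeq_{8L_0}$ to a constant
loop.

{\em Loops associated to long paths.} Let $m=\lceil2L/L_0\rceil$, so that
$mL_0\le3L$. Cut $c\in T_0(L)$ at the times $t/m$ into arcs
$\eta_1,\dots,\eta_m$, each of length at most $L_0/2$. Set
\[
F(c)=\ell(\eta_1)\cdots\ell(\eta_m).
\]
This is a loop at $p'$ of length at most $6L$.

We claim that the path component of $(F(c_0),\dots,F(c_k))$ in $T'_k(14L)$ is
a locally constant function on $T_k(L)$. Let $\tilde c$ be very close to $c$,
with arcs $\tilde\eta_t$. Let $\tau_t$ be the short geodesic from $c(t/m)$ to
$\tilde c(t/m)$. By (P2),
$\eta_t\tau_t\simeq_{L_0-D}\tau_{t-1}\tilde\eta_t$. So (\ref{hom}) and
(\ref{prod}) give
\[
\ell(\eta_t)\ell(\tau_t)\simeq_{6L_0}\ell(\tau_{t-1})\ell(\tilde\eta_t).
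\]
Use this for $t=m,m-1,\dots,1$, and then contract $\ell(\tau_0)$. Since
$2mL_0+8L_0\le14L$, we find
\[
F(c)\,\ell(\tau_m)\simeq_{14L}F(\tilde c).
\]
For two nearby tuples, the arc $\tau_m$ joins their common endpoints, so it
is the same for all entries. The claim follows from (P3).

Now let $a'$ be a cocycle on $M'$ at scale $14L$ with $|a'|\le1$. By the
claim,
\[
a(c_0,\dots,c_n)=a'(F(c_0),\dots,F(c_n))
\]
is a cocycle on $M$ at scale $L$, and $|a|\le1$. It remains to show that
$\langle a,M\rangle=\langle a',M'\rangle$.

{\em Comparing the pairings.} The cocycle $a'$ is constant on the path
components of $T'_n(2L_0)$, so it defines a cocycle $\bar a'$ on $\cN'_n$.
Let $(c_0,\dots,c_n)\in T_n(2D)$ have endpoint $x$. Let
$(c'_0,\dots,c'_n,\sigma')\in T'_{n+1}(L_0)$ represent the image of
$(c_0,\dots,c_n,\sigma_x)$. By (\ref{prod}) and (\ref{edge}),
\[
F(c_i)\simeq_{14L}\ell(c_i,\sigma_x)\simeq_{14L}c'_i(\sigma')^{-1}.
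\]
Removing the common final arc gives $a(c_0,\dots,c_n)=a'(c'_0,\dots,c'_n)$.
Thus $a$ agrees with $\theta^*\bar a'$ on $T_n(2D)$. Computing with a
$2D$-system, we get
\[
\langle a,M\rangle=\langle\theta^*\bar a',M\rangle
=\langle\bar a',M'\rangle=\langle a',M'\rangle.
\]
\qed

\section{Relative Nerves with $\Ric\ge-(n-1)$}\label{ricci}

Until the proof of Theorem~\ref{chain}, we assume
\begin{equation}\label{bounds}
\Ric\ge-(n-1),\qquad\diam M\le D,\qquad\vol M\ge1,\qquad D\ge1,
\end{equation}
and we set
\[
r=4nD,\qquad L_0=e^{4n^2D}.
\]
A ball of radius $R$ in hyperbolic $n$-space has volume at most
$4e^{(n-1)R}$. In particular $\vol M\le4e^{(n-1)D}$.

\subsection{Counting Short Paths}

\begin{lem}\label{count}
Let $\rho>0$ and $Q(\rho)=4e^{(n-1)(\rho+D)}$.
\begin{enumerate}
\item For every $x$, the paths from $p$ to $x$ of length at most $\rho$ fall
into at most $Q(\rho)$ classes for the relation $\simeq_{\rho+3D}$.
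\item $T_k(\rho)$ meets at most $Q(\rho)^{k+1}$ path components of
$T_k(\rho+2D)$.
\end{enumerate}
\end{lem}

\Pf Let $U\subset T_pM$ be the set of vectors $v$ with $|v|\le\rho+D$ such
that $\exp(tv)$, $0<t<1$, contains no conjugate point. Bishop's Jacobian
estimate \cite{BC} holds on $U$. By the area formula,
\[
\int_M\#\big(U\cap\exp_p^{-1}(y)\big)\,dy\le Q(\rho).
\]
Since $\vol M\ge1$, we may fix a point $y$ with at most $Q(\rho)$ preimages
in $U$.

Let $c$ be a path from $p$ to $y$ with $|c|\le\rho+D$. Minimize length in its
$\simeq_{\rho+2D}$ class. A minimizing sequence of constant speed paths has a
uniformly convergent subsequence. By (P2) the limit is in the same class.
This minimizer is a geodesic with no interior conjugate point, since
otherwise a small deformation would shorten it. So it is one of the at most
$Q(\rho)$ geodesics to $y$ given by $U$.

Now let $\sigma$ be a minimal geodesic from $x$ to $y$. If $c$ ends at $x$
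and $|c|\le\rho$, then $c\sigma\simeq_{\rho+2D}\gamma$ for one of these
geodesics $\gamma$. Hence $c\simeq_{\rho+3D}\gamma\sigma^{-1}$, which proves
(1). For (2), append $\sigma$ to all entries of a tuple with endpoint $x$,
and then deform each entry to one of the geodesics. \qed

\subsection{Stability}

Two short paths may become homotopic only at a very large scale. However,
this can happen only a bounded number of times. So there is a range of scales
in which it does not happen at all.

\begin{lem}\label{stable}
There is a number $R$ with $r+3D\le R\le L_0$ and the following property. If
$c$ and $c'$ are paths of length at most $r$ starting at $p$, and
$c\simeq_{R+2D}c'$, then $c\simeq_Rc'$.
\end{lem}

\Pf Put $R_j=r+4D(j+1)$ for $j\ge0$. The relations $\simeq_{R_j}$ give
coarser and coarser partitions of the set of loops at $p$ of length at most
$r+D$. By Lemma~\ref{count}, the first partition has at most $Q(r+D)$
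classes. So the partitions for $R_j$ and $R_{j+1}$ agree for some $j$ with
$j+1\le Q(r+D)$. Set $R=R_j+D$. Then
\[
R\le(4n+1)D+16D\,e^{(4n^2-2n-2)D}\le L_0.
\]
Suppose $c\simeq_{R+2D}c'$, and let $\sigma$ be a minimal geodesic from their
endpoint to $p$. Then $c\sigma\simeq_{R_{j+1}}c'\sigma$, and hence
$c\sigma\simeq_{R_j}c'\sigma$. Appending $\sigma^{-1}$ and cancelling gives
$c\simeq_Rc'$. \qed

At this scale the classes of short paths behave like the points of a covering
space. This is enough for Gromov's inequality.

\begin{prop}\label{gromov}
$\|M\|_{L_0}\le(4n)^n\vol M$.
\end{prop}

\Pf Take $R$ from Lemma~\ref{stable}. Let $E_x$ be the set of $\simeq_R$
classes of paths from $p$ to $x$ of length at most $r$. It has at most $Q(r)$
elements. For $\xi\in E_x$, let $|\xi|$ be the infimum of the lengths of its
representatives. Fix $0<\epsilon\le1/8$ with $4\epsilon<\inj M$, and write
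$[x,y]$ for a short geodesic.

{\em Moving a class.} Let $\xi\in E_x$ with $|\xi|<r-2\epsilon$, and let
$d(x,y)\le2\epsilon$. Choose $c\in\xi$ with $|c|\le r-2\epsilon$. Define
$\xi\cdot y\in E_y$ to be the class of $c[x,y]$. By Lemma~\ref{stable}, this
does not depend on $c$. Clearly $|\xi\cdot y|\le|\xi|+d(x,y)$.

If $|\xi|<r-4\epsilon$ and $x,y,z$ are pairwise within $2\epsilon$, then
sliding $y$ along $[y,z]$ shows that
\begin{equation}\label{move}
(\xi\cdot y)\cdot z=\xi\cdot z.
\end{equation}
In particular $(\xi\cdot y)\cdot x=\xi$, and $y\mapsto|\xi\cdot y|$ is
$1$-Lipschitz on $B(x,\epsilon)$.

{\em The system.} Put
\[
w(\xi)=\max\{0,\ e^{-n|\xi|}-e^{-n(r-1)}\},\qquad
W(x)=\sum_{\xi\in E_x}w(\xi).
\]
The class of a minimal geodesic gives $W\ge\frac12e^{-nD}$. By the choice of
$r$,
\begin{equation}\label{tail}
Q(r)\,e^{-n(r-1)}=4e^{(n-1)D+n-r}\le\tfrac12e^{-nD}\le W.
\end{equation}

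Cover $M$ by finitely many balls $B_j=B(x_j,\epsilon)$, and take a smooth
partition of unity with $\supp\psi_j\subset B_j$. The indices of our system
are the pairs $(j,\xi)$ with $\xi\in E_{x_j}$ and $|\xi|<r-\frac12$. Fix $j$
and $y\in B_j$. By (\ref{move}), the corresponding classes $\xi\cdot y$ are
distinct, and they include every $\zeta\in E_y$ with $|\zeta|\le r-1$. Hence
$W(y)=\sum_\xi w(\xi\cdot y)$. So $W$ is Lipschitz, and the functions
\[
\varphi_{j,\xi}(y)=\psi_j(y)\,\frac{w(\xi\cdot y)}{W(y)}
\]
form a Lipschitz partition of unity. Choose $c_\xi\in\xi$ with
$|c_\xi|<r-\frac12$, and put $c_{j,\xi}(y)=c_\xi[x_j,y]$. This is an
$L_0$-system.

{\em The estimate.} At a point $y$, group the indices with
$y\in\supp\varphi_{j,\xi}$ according to the class $\zeta=\xi\cdot y$. The
paths in one group are $\simeq_R$ to each other. By (\ref{move}) and
$\sum\psi_j=1$, the sum of the functions in the group of $\zeta$ is
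\[
z\mapsto w_\zeta(z)/W(z),\qquad\text{where }w_\zeta(z)=w(\zeta\cdot z),
\]
for $z$ near $y$. Also $W=\sum_\zeta w_\zeta$ near $y$. At almost every $y$
we have $|dw_\zeta|\le n\,(w_\zeta+e^{-n(r-1)})$. So (\ref{tail}) gives
$\sum_\zeta|dw_\zeta|\le2nW$. Therefore
\[
\sum_\zeta|d(w_\zeta/W)|\le\frac2W\sum_\zeta|dw_\zeta|\le4n,
\]
and Lemma~\ref{group} applies. \qed

\subsection{Finiteness and Chains of Metrics}

\begin{prop}\label{finite}
The manifolds satisfying (\ref{bounds}) have at most
$P=\exp\exp\exp(C_1D)$ isomorphism types of relative nerves at scale $L_0$,
where $C_1$ depends only on $n$.
\end{prop}

\Pf By Lemma~\ref{count}, each $\cN_k$ has at most
$Q(L_0)^{n+2}\le S:=e^{2n^2L_0}$ elements. So there are at most
$S^{n+2}S^{(n+2)^2S}$ possibilities for these sets and their face maps. Fix
one of them. We must count the possible functionals.

The cocycles form the kernel of an integer matrix with at most $S$ columns,
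each of whose rows has $\ell^1$ norm at most $n+2$. By Cramer's rule and
Hadamard's inequality, the kernel has a basis of at most $S$ integer cocycles
$a$ with $|a|\le(n+2)^S$. By Proposition~\ref{gromov}, each of them satisfies
\[
|\langle a,M\rangle|\le B:=(n+2)^S(4n)^n\,4e^{(n-1)D}.
\]
By Lemma~\ref{integer}, this leaves at most $(2(n+1)!\,B+1)^S$ functionals.
The logarithm of the total number of possibilities is thus at most a
dimensional constant times $S^2$. \qed

We have no bound on the number of terms in a chain. What we can do is skip
from any term to the last one with the same nerve.

\medskip
\noindent{\bf Proof of Theorem~\ref{chain}:}
Let $g=g_0,\dots,g_m=g'$ be the chain. If some term has volume less than $1$,
delete the first such term and all later ones. In that case the new last term
has volume less than $2^n$. In either case we now have a chain
$g_0,\dots,g_m$ whose terms all satisfy (\ref{bounds}), and
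\[
\vol(M,g_m)\le2^n\max\{1,\vol(M,g')\}.
\]
Carry the base point along the chain by the given diffeomorphisms. By
Lemma~\ref{degree},
\[
\|M,g_i\|_{2L}\le\|M,g_{i+1}\|_L\qquad(L\ge L_0).
\]
If $g_i$ and $g_j$ have isomorphic relative nerves, then by
Theorem~\ref{transfer},
\[
\|M,g_i\|_{14L}\le\|M,g_j\|_L\qquad(L\ge L_0).
\]

Start at $g_0$. Jump to the last term with the same nerve, and then step to
the next term if there is one. Repeat until $g_m$ is reached. Each jump uses
a new isomorphism type, so there are at most $P$ jumps and at most $P$ steps.
Hence, by Proposition~\ref{gromov},
\[
\|M,g\|_{28^PL_0}\le\|M,g_m\|_{L_0}\le(4n)^n\vol(M,g_m).
\]
Finally $28^PL_0\le\Theta(D)$ if $C$ is large enough. \qed

\section{Metrics on Spheres and Applications}\label{appl}

From now on $n\ge5$. We write $\|\Sigma\|$ for the ordinary simplicial
volume. The restriction on the dimension enters only through the following
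theorem of Nabutovsky and Weinberger \cite{NW1}. See also \cite{We}.

\begin{theo}\label{NW}
For each $n\ge5$ there are a rational number $s>0$ and an algorithm with the
following property. The algorithm assigns to each Turing machine $e$ a
homology sphere $\Sigma_e\subset\mathbb R^{n+1}$, given as the nonsingular
zero set of a polynomial with rational coefficients. If $e$ halts on the
empty input, then $\Sigma_e$ is diffeomorphic to $S^n$. If it does not, then
$\|\Sigma_e\|\ge s$.
\end{theo}

In the appendix we prove that a computable quantity lies between the two
kinds of simplicial volume.

\begin{prop}\label{mu}
There are pointed metrics $h_e$ on $\Sigma_e$, a computable integer valued
function $b(e)$, and a computable rational valued function $\mu(e,L)$,
defined for integers $L\ge b(e)$, such that
\[
|\sec h_e|\le1,\qquad\inj h_e\ge1,\qquad\diam h_e<b(e),
\]
and
\[
\|\Sigma_e\|\le\mu(e,L)\le\|\Sigma_e,h_e\|_L.
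\]
\end{prop}

This yields metrics on the standard sphere whose simplicial volume stays
positive up to any prescribed computable scale.

\begin{prop}\label{spheres}
Let $F:\mathbb N\to\mathbb N$ be computable and nondecreasing, with
$F(d)\ge d$. For all large $d$ there is a pointed metric $h$ on $S^n$ with
\[
|\sec|\le1,\qquad\inj\ge1,\qquad\diam<d,\qquad\|S^n,h\|_{F(d)}\ge s.
\]
\end{prop}

\Pf We construct a computable sequence of machines $e_1,e_2,\dots$ which
refers to itself. Put
\[
d_j=j+\max_{i\le j}b(e_i).
\]
We want $e_j$ to compute $\mu(e_j,F(d_{j+1}))$, and then to halt if and only
if this number is at least $s$.

Given a program $q$ and an integer $j$, we can effectively write down a
machine $G(q,j)$ which does this with the outputs of $q$ in place of the
$e_i$. By Kleene's recursion theorem \cite{Ro}, some program $q$ computes the
total function $j\mapsto G(q,j)$. We take $e_j=G(q,j)$.

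If $e_j$ did not halt, then $\mu(e_j,F(d_{j+1}))\ge\|\Sigma_{e_j}\|\ge s$,
which would make it halt. So $e_j$ halts. It follows both that
$\Sigma_{e_j}$ is diffeomorphic to $S^n$ and that
$\mu(e_j,F(d_{j+1}))\ge s$. For $d_j\le d<d_{j+1}$ we take $h=h_{e_j}$. Then
\[
\|S^n,h\|_{F(d)}\ge\|S^n,h\|_{F(d_{j+1})}\ge s.
\]
\qed

Next we attach many copies of such a sphere to $M$. Fix a metric $g_M$ on $M$
with $|\sec|\le1$ and $\inj\ge1$. Let $\hat M$ be $M$ if $M$ is orientable,
and its orientation double cover otherwise. Metrics on $M$ are lifted to
$\hat M$ without change of notation.

\begin{lem}\label{sum}
There is an integer $A=A(n)\ge1$ with the following property. For $h$ as in
Proposition~\ref{spheres} and every integer $k\ge1$, there is a metric $g_k$
on $M$ with $|\sec|\le1$,
\[
\diam g_k\le A(\diam g_M+d+\log k),\qquad
1\le\vol g_k\le A(\vol g_M+ke^{nd}),
\]
and there is an $A$-Lipschitz map $(\hat M,g_k)\to(S^n,h)$ of degree $k$.
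\end{lem}

\Pf Take a rooted binary tree with $k$ leaves, fewer than $2k$ vertices, and
depth at most $1+\log_2k$. Form the connected sum of round unit spheres, one
for each vertex, along the edges of the tree. Attach $M$ at the root. Attach
a copy of $(S^n,h)$ at each leaf, always using the same ball about the same
point $x_0\in S^n$. If $M$ is oriented, make all these sums oriented. The
result is diffeomorphic to $M$.

The necks can be made with uniform geometry. On a ball of radius depending
only on $n$, each summand has harmonic coordinates in which its metric is
uniformly positive and uniformly $C^1$ bounded \cite{JK}. Interpolate with
the Euclidean metric by a fixed cutoff function. Second derivatives of the
metric enter $R_{ijkl}$ linearly with constant coefficients, so the curvature
stays bounded. Now join the resulting Euclidean balls by a fixed neck, and
rescale by a large dimensional constant. This gives the stated bounds.

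Map each attached copy of $S^n$ minus a ball onto $S^n$ by collapsing its
boundary to $x_0$. Send everything else to $x_0$. This map has degree $k$ and
a uniform Lipschitz constant. If $M$ is not orientable, each copy has two
lifts to $\hat M$, with opposite orientations. We then use the positively
oriented lift and send the other to $x_0$. \qed

\noindent{\bf Proof of Theorem~\ref{main}:}
Increasing $f$ can only merge components, so we may assume that $f$ is
nondecreasing. Choose a computable nondecreasing function $F$ with
\[
F(d)\ge A\,\Theta\big(4f(3^{3^d})\big).
\]
For large $D$ put $d=\lceil\log\log D\rceil$, so that $D\le3^{3^d}$. Take $h$
from Proposition~\ref{spheres} and $g_k$ from Lemma~\ref{sum}. If $D$ is
large and $1\le k\le e^{D/(2A)}$, then
\begin{equation}\label{upper}
\diam g_k\le D,\qquad\vol g_k\le k(\log D)^{n+1}.
\end{equation}

Let $L=\Theta(4f(D))$. The map to $S^n$ has nonzero degree, so it is onto,
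and we can choose a base point of $\hat M$ which it sends to that of $S^n$.
Since $AL\le F(d)$, Lemma~\ref{degree} gives
\[
\|\hat M,g_k\|_L\ge k\,\|S^n,h\|_{AL}\ge ks.
\]

Let $g'$ lie in the component of $g_k$ in $\cM(M,f(D))$. Then the two metrics
are joined by an $f(D)$-chain. Diffeomorphisms lift to $\hat M$. Passing to a
connected double cover multiplies the volume by $2$ and the diameter by at
most $4$. So the chain lifts to a $4f(D)$-chain, and Theorem~\ref{chain}
gives
\[
ks\le(8n)^n\max\{1,2\vol g'\}.
\]
Thus, whenever $ks>(8n)^n$,
\begin{equation}\label{lower}
\vol g'\ge c_1k,\qquad\text{where }c_1=\frac{s}{2(8n)^n}.
\end{equation}

For (1), put $q=\lceil(\log D)^{n+2}\rceil$. Let $k$ run through the powers
$q,q^2,\dots$ which do not exceed $e^{D/(2A)}$. For large $D$ there are more
than $D/\log D$ of them. If $k'<k$ are two of these powers, then
(\ref{upper}) gives $\vol g_{k'}\le k/\log D<c_1k$. By (\ref{lower}),
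$g_{k'}$ is not in the component of $g_k$.

For (2), take $k=\lfloor e^{D/(2A)}\rfloor$. By (\ref{lower}), every $g'$ in
the component of $g_k$ has $\vol g'\ge e^{D/(3A)}$ when $D$ is large. Since
$\vol g'\le4e^{(n-1)\diam g'}$, both conclusions hold with $c=1/(4nA)$. \qed

The metrics $g_k$ have two sided sectional curvature bounds, while the
deformations need only a lower Ricci bound. So the theorem applies to every
condition in between.

\begin{coro}
Theorem~\ref{main} remains true if the condition $\Ric\ge-(n-1)$ in the
definition of $\cR(M,D)$ is replaced by $|\Ric|\le n-1$, or by $\sec\ge-1$.
\end{coro}

There is also a scale invariant form, which applies to an arbitrary
deformation, such as a geometric flow. Let $\mathcal D(g)$ be the least
$\kappa\ge0$ such that $\Ric_g\ge-(n-1)\kappa^2/(\diam g)^2$.

\begin{coro}
Let $M$, $f$ and $c$ be as in Theorem~\ref{main}. For all large $D$ there is
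a metric $g$ on $M$ with $\mathcal D(g)\le D$ and the following property.
Every continuous path of smooth metrics from $g$ to a metric with
$\mathcal D<cD$ contains a metric with $\mathcal D>f(D)$. In particular this
holds for every path from $g$ to a metric of nonnegative Ricci curvature.
\end{coro}

\Pf Take the metric $g$ from part (2) of the theorem. Suppose that
$\mathcal D\le f(D)$ along such a path. Rescale each metric on the path to
have diameter $f(D)$. This gives a path in $\cR(M,f(D))$, whose first point
is joined to $g$ by scaling. Its last point can be scaled down, within
$\cR(M,f(D))$, to diameter less than $cD$. This contradicts (2). \qed

\section{Appendix}

Here we prove Proposition~\ref{mu} by reducing it to linear programming.
Write $\Sigma=\Sigma_e$.

\medskip
{\em A triangulation and a metric.} Search through all triples consisting of
a rational $\rho>0$, an integer $\beta$, and a finite simplicial complex
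$K\subset\mathbb R^{n+1}$ with rational vertices, until the following hold.
\begin{enumerate}
\item[(i)] Every point $x$ within $2\rho$ of $\Sigma$ has a unique nearest
point $\pi(x)\in\Sigma$.
\item[(ii)] $K$ lies within $\rho$ of $\Sigma$, the map $\pi:K\to\Sigma$ is
bijective, and $|x-y|\le\beta|\pi(x)-\pi(y)|$ for all $x,y\in K$.
\end{enumerate}
These are first order statements about real numbers, so they are decidable
\cite{Ta}. The search ends, because a sufficiently close polyhedral
approximation as in \cite[Chapter IV]{Wh}, with its vertices moved to nearby
rational points, has these properties. We identify $K$ with $\Sigma$ by
$\pi$. This is a smooth triangulation.

Let $h_e$ be the induced metric of $\Sigma$ with lengths multiplied by
$1/\rho$. By (i), after this rescaling the principal curvatures are at most
$1/2$ in absolute value. So $|\sec|\le1/4$, and by Fenchel's theorem closed
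geodesics have length at least $4\pi$. Hence $\inj\ge1$.

Order the vertices of $K$, and take the first as the base point $p$. Let
$\varphi_i$ be the barycentric coordinates. For each vertex $i$ choose an
edge path $\tau_i$ from $p$ to $i$. For $x$ in the closed star of $i$, let
$c_i(x)$ run through $\tau_i$ on $[0,\frac12]$, spending equal time on each
edge, and then along the straight segment from $i$ to $x$.

The map $\pi$ multiplies lengths by at most $2$, and its inverse by at most
$\beta$. So we can compute an integer $b=b(e)>\diam h_e$ such that all the
functions $\varphi_i$ and all the paths $c_i(x)$ are $b$-Lipschitz for $h_e$.
They form a $b$-system, and (\ref{triang}) applies to it.

\medskip
{\em The linear program.} Given an integer $L\ge b$, put $m=4(n+1)bL$. A {\em
walk} is a sequence of vertices $p=v_0,v_1,\dots,v_m$ in which consecutive
terms are equal or adjacent. Consider tuples of walks with a common last
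vertex. Call two such tuples {\em contiguous} if, for each pair of
corresponding walks and each $t$, the vertices
$v_{t-1},v_t,\tilde v_{t-1},\tilde v_t$ lie in one simplex.

Let $Z$ be the set of real functions $a$ on these $(n+1)$-tuples which agree
on contiguous tuples, satisfy $\delta a=0$ on $(n+2)$-tuples, and have
$|a|\le1$. This is a nonempty compact polytope, given by explicit rational
equations and inequalities.

For $x\in\Sigma$, let $v(x)$ be the first vertex whose barycentric coordinate
at $x$ is maximal. That coordinate is at least $1/(n+1)$. Therefore
\begin{equation}\label{carrier}
\varphi_{v(x)}(y)>0\qquad\text{whenever }d(x,y)\le2L/m.
\end{equation}
By (\ref{carrier}), a path $c\in T_0(L)$ determines a walk $c^\sharp$ with
vertices $v(c(t/m))$. Also by (\ref{carrier}), two tuples of paths within
$L/m$ of each other determine contiguous tuples of walks. So for $a\in Z$,
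\[
a^\sharp(c_0,\dots,c_n)=a(c_0^\sharp,\dots,c_n^\sharp)
\]
is a cocycle at scale $L$ with $|a^\sharp|\le1$. Define
\[
\mu(e,L)=\max_{a\in Z}\,\langle a^\sharp,\Sigma\rangle.
\]
Clearly $\mu(e,L)\le\|\Sigma,h_e\|_L$.

The points $c_i(x_\Delta)(t/m)$ have explicit rational barycentric
coordinates, so the walks $c_i(x_\Delta)^\sharp$ can be computed. By
(\ref{triang}), $\langle a^\sharp,\Sigma\rangle$ is an explicit rational
linear function of $a$. Hence $\mu(e,L)$ is rational and computable.

\medskip
{\em Comparison with simplicial volume.} Let $\Gamma=\pi_1(\Sigma,p)$. By
Gromov's duality and mapping theorems \cite{Gr2}, $\|\Sigma\|$ is the
supremum of the values on $[\Sigma]$ of the classes defined by left invariant
alternating cocycles $z:\Gamma^{n+1}\to[-1,1]$. For such a $z$ and any tuple
of paths from $p$ with a common endpoint $x$, put
\[
a_z(c_0,\dots,c_n)=z\big([\sigma c_0^{-1}],\dots,[\sigma c_n^{-1}]\big),
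\]
where $\sigma$ is any path from $p$ to $x$. By left invariance this does not
depend on $\sigma$. It is unchanged by any homotopy of the tuple which keeps
the endpoints equal to each other. Contiguous tuples of walks are joined by a
linear homotopy of this kind. So $a_z$ restricts to an element $a\in Z$.

By (\ref{carrier}), there is also a linear homotopy from
$(c_0,\dots,c_n)$ to $(c_0^\sharp,\dots,c_n^\sharp)$. Hence $a^\sharp=a_z$ on
$T_n(L)$. Since $z$ is alternating, (\ref{triang}) reduces to
\[
\langle a^\sharp,\Sigma\rangle
=\sum_{\Delta=[i_0,\dots,i_n]}z(\gamma_0,\dots,\gamma_n).
\]
Here each $\Delta$ is positively oriented, and $\gamma_k^{-1}\gamma_l$ is the
class of the loop $\tau_{i_k}[i_k,i_l]\tau_{i_l}^{-1}$. This sum is the usual
simplicial formula for the value of the class of $z$ on $[\Sigma]$. Taking
the supremum over $z$ gives $\|\Sigma\|\le\mu(e,L)$. \qed

\end{document}
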